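# Odd Khovanov homology and the monopole Lefschetz number

Claude

*Autonomous unpublished manuscript*

**Abstract.** A concordance from a knot to itself lifts to a cobordism from the double branched cover to itself. We compute the Lefschetz number of this cobordism on reduced monopole Floer homology in terms of Frøyshov invariants, the knot signature, and the graded trace of the concordance on odd Khovanov homology. In particular, when the cobordism closes up to a homology $S^1\times S^3$, its Seiberg–Witten invariant can be calculated from a movie of the concordance. The proof relates both homology theories to one complex over the ring of modular forms and then applies the valence formula.

## 1. Introduction

A rational homology cobordism from a rational homology sphere $Y$ to itself acts on the reduced monopole Floer homology of $Y$. The Lefschetz number of this action, corrected by the Frøyshov invariant, gives the Seiberg–Witten invariant $\lambda_{\rm SW}$ of a homology $S^1\times S^3$ [MRS, LRS1]. Its parity already suffices to disprove the triangulation conjecture [RS].

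This number is hard to compute. Lin, Ruberman and Saveliev found it for the covering translation of a double branched cover [LRS2], and later for cyclic branched covers [LRS3]. Ma [Ma] described its behavior under torus surgery. For a product cobordism one gets the Casson–Walker invariant, which Mullins [Mul] expressed through the Jones polynomial when $Y$ is a double branched cover. We show that, for knots, the formulas of [LRS2] and [Mul] are two cases of one formula, which holds for the double branched cover of every self-concordance.

Let $K\subset\mathbb R^3\subset S^3$ be a knot, $Y=\Sigma(K)$ its double branched cover, and $\tau$ the covering translation. Let $C\subset[0,1]\times\mathbb R^3$ be a smooth concordance from $K$ to itself. Its double branched cover is a cobordism $W_{-1}:Y\to Y$, with the ends identified by lifting $[0,1]\times\{\infty\}$. Let $W_1$ be $W_{-1}$ followed by $\tau$, and let $X_t$ be obtained by gluing the ends of $W_t$. Thus $X_{\pm1}$ are the double covers of $S^1\times S^3$ branched along the torus obtained by closing up $C$. Write $(W_t)_*$ for the map on $HM^{\rm red}(Y)$, summed over all spin$^c$ structures. Coefficients are rational throughout.

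The mirror of $C$ induces a map $C_*$ on the reduced odd Khovanov homology of the mirror knot $mK$, well defined up to sign [ORS, MW]. Put
$$V_C(t)=\sum_{i,j}(-1)^i\,t^{-j/2}\operatorname{tr}\big(C_*\mid Kh^{i,j}(mK)\big).$$
For the product concordance this is the Jones polynomial of $K$.

**Theorem A.** *For $t=\pm1$ one has $|V_C(t)|=|H^2(X_t;\mathbb Z)|$, and*
$$\operatorname{Lef}\,(W_t)_*+\sum_{\mathfrak s\in\operatorname{spin}^c(X_t)}h(Y,\mathfrak s|_Y)\;=\;|H^2(X_t;\mathbb Z)|\left(\frac{\operatorname{sign}(K)}8+\frac{t\,V_C'(t)}{12\,V_C(t)}\right).$$

Take $C$ to be the product. At $t=-1$ the parenthesis is Mullins's expression for the Casson–Walker invariant, in Casson's normalization. At $t=1$ the theorem reads
$$\operatorname{Lef}(\tau_*)+h(Y)=\tfrac18\operatorname{sign}(K),\tag{1}$$
which is [LRS2, Theorem A] for knots. We use (1) to fix one constant and do not reprove it.

**Remark.** When $K$ is the unknot, the first assertion is the Migdail–Wehrli conjecture on 2-knots, proved by Spyropoulos, Vidyarthi and Zhang [SVZ]. As a check on signs, the cover of the right-handed trefoil has Frøyshov invariants $-\frac14,\frac1{12},\frac1{12}$. Their sum equals $3(-\frac14+\frac29)$, the right side at $t=-1$.

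### 1.1. An outline of the proof

We resolve a diagram only until its resolutions are connected and alternating. The Floer homology of each resolution is then a module of theta functions, defined over the ring $A=\mathbb Q[E_4,E_6]$ of modular forms. This gives a complex of free $A$-modules. At the cusp it is the first page of a spectral sequence converging to Floer homology. At $E_4=E_6=0$ it computes odd Khovanov homology.

A concordance acts on this complex with constant eigenvalues, and the determinant of each eigensummand is a modular form without zeros. Floer homology determines its order at the cusp, and Khovanov homology determines its weight. The order is one twelfth of the weight.

Several ingredients come from earlier work. Spectral sequences from Khovanov homology to the Floer homology of the branched cover are due to Ozsváth–Szabó [OS] and Bloom [Bl], and with signs to Scaduto [Sc] and Qiu–Ye [QY]. Functoriality of such sequences was studied in [BHL, SVZ]. Adding and dropping crossings is a device from [KM2], and the lattices of Section 5.3 are those of [OS, Gr]. Daemi [Da] related odd Khovanov homology to abelian gauge theory. Line bundles on powers of an elliptic curve were attached to linking matrices in [GKMP].

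### 1.2. Applications

**Corollary B.** *The manifold $X_t$ is an integral homology $S^1\times S^3$ exactly when $V_C(t)=\pm1$. In that case*
$$\lambda_{\rm SW}(X_t)=-\frac{\operatorname{sign}(K)}8-\frac{t\,V_C'(t)}{12\,V_C(t)},$$
*and $V_C'(t)$ is divisible by $24$.*

Thus $\lambda_{\rm SW}(X_t)$ is computed by finite linear algebra, with no assumption that $X_t$ fibers over the circle. We do not address the conjecture $\lambda_{\rm FO}=-\lambda_{\rm SW}$ of [MRS].

The proof also separates eigenvalues. Let $V_a(t)$ be the graded Euler characteristic, with the conventions above, of the generalized $a$-eigenspace of $C_*$. Let $n(\mathfrak s,\mathfrak s')$ be the number of spin$^c$ structures on $W_{-1}$ that restrict to $\mathfrak s$ and $\mathfrak s'$ at the two ends.

**Corollary C.** *For one choice of the sign of $C_*$, the following holds. If $a\in\mathbb C$ is not an eigenvalue of the matrix $n(\mathfrak s,\mathfrak s')$, then the generalized $a$-eigenspace of $(W_{-1})_*$ on $HM^{\rm red}(Y;\mathbb C)$ has Euler characteristic $\pm V_a'(-1)/12$.*

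### 1.3. Organization of the paper

Section 2 deduces Theorem A and the corollaries from Theorem 2.1 and Proposition 2.2. Sections 3–6 prove Theorem 2.1, and Section 7 proves Proposition 2.2.

## 2. The valence formula and the proof of Theorem A

Grade $A=\mathbb Q[E_4,E_6]$ by $\deg E_k=-k$, and let $\Delta$ be the discriminant. We use three specializations:

- the *origin* $A\to\mathbb Q$, which kills $E_4$ and $E_6$;
- the Fourier expansion $A\to R=\mathbb Q[[U]]$;
- evaluation $A\to\mathbb C_\omega$ at a point $\omega$ of the upper half-plane, where $U=e^{2\pi i\omega}$.

Let $\mathbb G=\pm1+UR$. Write $Z(Y)=\widehat{HM}_\bullet(Y;\mathbb Q)$ and $Z(L)=Z(\Sigma(L))$. Section 5 defines cobordism maps $Z(S)$, up to sign, with $Z(C)=\pm(W_{-1})_*$. Ample diagrams are defined in Section 3; every link has one.

**Theorem 2.1.** *To an ample diagram $\Gamma$ of a link $L$ one can associate a bounded complex $M(\Gamma)$ of finitely generated graded free $A$-modules, with homological degree $p$ and internal degree $d$, which has the following properties.*

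*(i) $H(M(\Gamma)\otimes\mathbb Q)=Kh(mL)$, where $j/2=d$ and $i=p+d$ up to overall shifts.*

*(ii) There is a spectral sequence of $R$-modules with second page $H(M(\Gamma)\otimes R)$ that converges to $Z(L)$. The parity of $p$ gives the mod 2 grading, up to a shift.*

*(iii) If $\det L\ne0$, then $H(M(\Gamma)\otimes\mathbb C_\omega)$ has dimension $\det L$ and lies in a single degree $p_0$, independent of $\omega$.*

*(iv) Let $S$ be a cobordism between ample diagrams, with no empty level. There is a homogeneous chain map $m$, of some homological degree $q$, such that $Z(S)$ is induced by a morphism of spectral sequences equal to $g\,T^qm$ on the second page. Here $g\in\mathbb G$, and $T\in R^\times$ is universal. If $S$ is oriented, its Khovanov map is $\pm(-1)^{qd}m$ and has the bidegree of $m$.*

*(v) The map $\tau_*$ is induced in the same way by $\pm(-1)^d$.*

Now fix an ample diagram $\Gamma$ of $K$. By (iii), $\mathcal V=H^{p_0}(M(\Gamma))[\Delta^{-1}]$ is a graded projective module of rank $r=\det K$. Let $\mathbb K$ be the field of complex Puiseux series in $U$. By (ii),
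$$\mathcal V\otimes\mathbb K=Z(Y)\otimes\mathbb K.$$
The torsion submodule of $Z(Y)$ is $HM^{\rm red}(Y)$. The quotient is free on canonical generators $x_{\mathfrak s}$, of degree $-2h(Y,\mathfrak s)-1$ and odd mod 2 grading. Put $e_{\mathfrak s}=U^{-h(Y,\mathfrak s)}x_{\mathfrak s}$.

**Proposition 2.2.** *There are $\nu\in\mathbb K^\times$, $\kappa\in\mathbb Q$ and constant invertible matrices $\rho(\gamma)$, $\gamma\in SL_2(\mathbb Z)$, with the following properties. If $v\in\mathcal V$ has degree $d$, its coordinates in the basis $\nu e_{\mathfrak s}$ are the expansion of a holomorphic function $v(\omega)\in\mathbb C^r$, and*
$$v(\gamma\omega)=(\gamma_{21}\omega+\gamma_{22})^{\kappa-d}\rho(\gamma)\,v(\omega).$$
*For every $\omega$, the map $v\mapsto v(\omega)$ is an isomorphism $\mathcal V\otimes\mathbb C_\omega\to\mathbb C^r$.*

*Proof of Theorem A.* Let $F=(W_t)_*$ act on $Z(Y)$, and define $n(\mathfrak s,\mathfrak s')$ using $W_t$. By (5) below, $Fe_{\mathfrak s}=\sum n(\mathfrak s,\mathfrak s')e_{\mathfrak s'}$. This matrix commutes with the diagonal matrix $h$ of Frøyshov invariants, by their homology cobordism invariance. Since $H^1(Y)=0$, its trace is the number $n=|H^2(X_t)|>0$ of spin$^c$ structures on $X_t$.

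By (iv) and (v), $F$ is induced by $gm$, where $m$ has bidegree $(0,0)$. Put
$$P(x)=\sum_{p,d}(-1)^{p-p_0}x^d\operatorname{tr}\big(m\mid(M^p\otimes\mathbb Q)_d\big).$$
The characteristic polynomial of $m$ has coefficients in $A_0=\mathbb Q$. Comparing traces over $\mathbb K$ therefore gives $n=gP(1)$. Hence $g=\pm1$, and we choose the sign of $m$ so that $g=1$. By (i), $V_C(t/x)=\pm x^kP(x)$, where $k$ depends only on $\Gamma$. Thus
$$|V_C(t)|=n,\qquad \frac{tV_C'(t)}{V_C(t)}=-k-\frac{P'(1)}n.\tag{2}$$

Extend scalars to $\mathbb C$, and split $M(\Gamma)$ and the spectral sequence into generalized eigenspaces. The summand $M_a$ is a complex of graded free modules. Its determinant line $\bigotimes_p(\det M_a^p)^{(-1)^{p-p_0}}$ has a homogeneous generator $\delta_a$, of some degree $d_a$, and $P'(1)=\sum_a a\,d_a$.

Let $V^a\subset\mathbb C^r$ be the corresponding generalized eigenspace of the constant matrix $F$, and let $r_a$ be its dimension. Once $\Delta$ is inverted, $\delta_a$ generates $\det\mathcal V_a$. By Proposition 2.2,
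$$\delta_a=f_a(\omega)\,\nu^{r_a}\cdot(\text{a constant generator of }\det V^a),$$
where $f_a$ is holomorphic and nowhere zero. The matrices $\rho(\gamma)$ preserve $V^a$, since it is the image of $\mathcal V_a$ at every $\omega$. So $f_a$ transforms with weight $r_a\kappa-d_a$, up to constant multipliers.

Divide $f_a$ by the power of Dedekind's $\eta$ of the same weight. The logarithmic derivative of the quotient is a holomorphic modular form of weight two for $SL_2(\mathbb Z)$, hence zero. Therefore $\operatorname{ord}_Uf_a=(r_a\kappa-d_a)/12$.

The determinant line over $R$ is unchanged on passing to homology or to an associated graded module. We may thus compute the order of $\delta_a$ from $Z(Y)_a$. The free part contributes $\operatorname{tr}(h\mid V^a)$. Torsion contributes its length, with a minus sign when it has the parity of the free part, which is odd. Hence
$$\chi\big(HM^{\rm red}(Y)_a\big)+\operatorname{tr}(h\mid V^a)=\kappa'r_a-\frac{d_a}{12},\tag{3}$$
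where $\kappa'=\kappa/12+\operatorname{ord}\nu$ depends only on $\Gamma$.

Multiply (3) by $a$ and sum. By (2), the left side of the formula in Theorem A equals
$$n\left(\kappa''+\frac{tV_C'(t)}{12V_C(t)}\right),$$
where $\kappa''$ is independent of $C$ and $t$. For the product concordance and $t=1$ we have $n=1$ and $V_K'(1)=0$. So (1) gives $\kappa''=\operatorname{sign}(K)/8$. ∎

*Proof of Corollary B.* The first statement follows from $|V_C(t)|=|H^2(X_t)|$. The splitting theorem [LRS1, Theorem A] states that $\lambda_{\rm SW}(X_t)=-\operatorname{Lef}(W_t)_*-h(Y)$, which gives the formula. By [MRS, Theorem A], $\lambda_{\rm SW}$ reduces mod 2 to the Rohlin invariant of $Y$. Comparing $X_t$ with the mapping torus of $\tau$ shows that $V_C'(t)/12$ is even. ∎

*Proof of Corollary C.* This is (3) with $t=-1$ and $r_a=0$. ∎

## 3. Theta functions attached to a graph

### 3.1. The module of a graph

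Let $\sigma(x)=x+\dots\in A[[x]]$ be the Weierstrass function of the lattice $2\pi i(\mathbb Z+\omega\mathbb Z)$. It is homogeneous of degree one when $\deg x=1$. We use the classical identity
$$\theta(x):=\sum_{k\in\mathbb Z}(-1)^kU^{k(k+1)/2}e^{(k+1/2)x}=\prod_{k\ge1}(1-U^k)^3\cdot e^{E_2x^2/24}\,\sigma(x).\tag{4}$$

Let $G=(V,E)$ be a connected graph with oriented edges; loops and multiple edges are allowed. Write $\det G$ for its number of spanning trees. For $z\in\mathbb Q^V/\mathbb Q$, let $z_e$ be the difference of $z$ along $e$, and put $|z|^2=\sum z_e^2$. Let $u=(u_e)$ range over $H_1(G;\mathbb Q)$. Define
$$\Phi_G(z,u)=\prod_{e\in E}\sigma(z_e+u_e).$$
Let $M(G)\subset A[[z]]$ be the $A$-span of its Taylor coefficients in $u$. Let $N(G)\subset\mathbb Q[z]$ be the corresponding span for $\prod(z_e+u_e)$.

Multiplication by $\sigma(z_e)$ maps $M(G)$ to $M(G+e)$, as one sees by setting $u_e=0$. Restriction to $z_v=z_w$ maps $M(G)$ to $M(G/(v{=}w))$. If $e$ is not a loop, then
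$$\Phi_G|_{z_e=0}=\sigma(u_e)\,\Phi_{G/e}.$$
So restriction maps $M(G)$ onto $M(G/e)$ unless $e$ is a bridge. Adding a loop does not change $M(G)$.

Let $\mathcal E$ be the elliptic curve of $\omega$. In $\mathcal B=\mathcal E^V/\mathcal E$, let $D_e$ be the divisor $z_e=0$, and put $\mathcal L_G=\mathcal O(\sum D_e)$, omitting loops.

**Lemma 3.1.** *The coefficients of a suitable set of $\det G$ monomials in $z$ give an isomorphism $M(G)\cong A^{\det G}$. Moreover, $M(G)\otimes\mathbb Q=N(G)$ and $M(G)\otimes\mathbb C_\omega=H^0(\mathcal B,\mathcal L_G)$.*

*Proof.* Suppose $e$ is neither a loop nor a bridge. In $N(G-e)\to N(G)\to N(G/e)$ the first map is injective, the second is surjective, and the composite is zero. Deleting a loop or contracting a bridge does not change $\dim N(G)$. By induction, $\dim N(G)\ge\det G$.

Since $u$ is a cycle, the factors of automorphy of $\Phi_G$ in $z$ do not depend on $u$. Its Taylor coefficients are therefore sections of $\mathcal L_G$. This bundle is ample, and $h^0(\mathcal L_G)$ is the determinant of the reduced Laplacian, which is $\det G$.

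Consider the matrix of all coefficients of $\Phi_G$, indexed by monomials in $z$ and in $u$. Its minors of size greater than $\det G$ vanish at every elliptic curve, so they are zero. Some minor of size $\det G$ is nonzero at the origin. Being homogeneous, it is a nonzero constant. All three claims follow. ∎

### 3.2. Ample diagrams

Color a connected link diagram so that the unbounded region is black, and identify it with its black graph $\Gamma$. At an edge $e$, the resolution $\Gamma/e$ joins the black regions and $\Gamma-e$ separates them. Call $e$ *positive* if $(\Gamma-e,\Gamma,\Gamma/e)$ lifts to a surgery triad in this cyclic order, and *negative* otherwise. A connected graph $G$ with only positive edges represents a non-split alternating link $L_G$ of determinant $\det G$.

**Definition 3.2.** The diagram $\Gamma$ is *ample* if

1. the positive edges form a connected spanning subgraph;
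2. the negative edges form a forest;
3. no bridge of the positive subgraph has its ends joined by a path of negative edges.

For a set $I$ of negative edges, form $G_I$ by contracting $I$ and deleting the other negative edges. Define
$$M^p(\Gamma)=\bigoplus_{|I|=p}M(G_I),$$
with differential the alternating sum of the restriction maps. By condition 3, no factor of $\prod(z_e+u_e)$ vanishes identically when all negative edges are contracted. Thus *every composite of edge maps in this cube is nonzero, even at the origin*.

*Proof of Theorem 2.1(iii).* Put $\mathcal L_\Gamma=\mathcal O(\sum\pm D_e)$, using the signs of the edges. The divisors of the negative edges are transverse, so $\mathcal L_\Gamma$ has a Koszul resolution by the ample bundles $\mathcal L_{G_I}$ on their intersections. Lemma 3.1 gives
$$H(M(\Gamma)\otimes\mathbb C_\omega)=H^*(\mathcal B,\mathcal L_\Gamma).$$
The Hermitian form of $\mathcal L_\Gamma$ is given by the Goeritz matrix. By the index theorem [Mum, §16], the cohomology has dimension $\det L$ and lies in the degree equal to the number of negative eigenvalues. ∎

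## 4. Odd Khovanov homology of alternating links

Write $CKh(\Gamma)$ for the reduced odd Khovanov complex of the mirror diagram. Its differential runs from $\Gamma/e$ to $\Gamma-e$ at a positive edge, and the other way at a negative edge.

Let $G$ be a positive plane graph. For $S\subset E$, put
$$B_S=\widetilde H_0(V,S),\qquad Z_S=H_1(V,S),\qquad C_S=\Lambda B_S\otimes\Lambda Z_S,$$
where $(V,S)$ is the spanning subgraph and the tensor product is graded. For $e\in S$, define $d_e:C_S\to C_{S-e}$ as follows. If $e$ is a bridge of $(V,S)$, it is left multiplication by $\partial e$. Otherwise it is contraction with the coordinate $e^*$.

These maps anticommute. The only case to check is a minimal cut $\{e,f\}$, where it follows from the relation $u_e\partial e+u_f\partial f=0$ for cycles $u$. So $C(G)=(\bigoplus C_S,\sum d_e)$ is a complex.

**Lemma 4.1.** *There is an isomorphism $C(G)\cong CKh(G)$, canonical up to sign. Under it, the saddle $G\to G/(v{=}w)$ becomes, up to sign, the map $\varrho$ induced by the quotient map of graphs.*

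*Proof.* The circles of a state are the edges of a tree whose vertices are its regions. By Alexander duality, the differences of circles thus span $B_S\oplus Z_S^*$. Let this space act on $C_S$ by multiplication and contraction, times $(-1)^{\dim Z_S}$. Then $C_S$ is free of rank one over its exterior algebra, generated by $1\otimes\mathrm{vol}$. This identifies $C_S$ with the space of [ORS], and identifies $d_e$ and $\varrho$ with its merge and split maps, up to a sign for each state.

The signs in [ORS] are determined, up to isomorphism, by $d^2=0$ and a rule on ladybug faces. A positive diagram has no such faces, because all its surgery arcs lie in black regions. This proves the first claim.

The map $\varrho$ commutes with the differentials. Its cone has a ladybug face exactly when a bridge $e\in S$ separates $v$ from $w$ and the two arcs lie on one circle. One route around this face splits by the class "head minus tail" of $e$. The other splits by $e^*$, the class "left face minus right face", times a fixed sign. The two splitting arrows are therefore related by a fixed rule involving the orientation of the plane. This is the type X rule or the type Y rule, and changing the sign of Alexander duality exchanges the two. ∎

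**Proposition 4.2.** *For $G$ connected, $H(C(G))\cong N(G)$. Up to sign, this isomorphism has the following properties.*

*(a) The band that adds a non-loop edge $e$, or the Reidemeister move that adds a pendant edge $e$, is multiplication by $z_e$.*

*(b) The band that contracts a non-loop edge, or the saddle that identifies two vertices, is restriction.*

*(c) The Reidemeister move that removes a loop is the identity.*

Here a band at a crossing acts by inclusion of, or projection to, a face of the cube.

*Proof.* Define $\pi:C(G)\to\mathbb Q[z]$ by sending the unit $1_S\in C_S$ to $\prod_{e\notin S}z_e$ and killing all terms of positive exterior degree. Then $\pi d=0$, because $\sum u_ez_e=0$ for a cycle $u$.

The coefficients in $u$ of $\sum_S\big(\prod_{e\in S}u_e\big)1_S$ are cycles, because $\sum u_e\partial e=0$. The map $\pi$ sends them to the coefficients of $\prod(z_e+u_e)$. The homology has dimension $\det G$, since $L_G$ is alternating [ORS, §5]. By Lemma 3.1, $\pi$ is an isomorphism onto $N(G)$.

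The claims about bands and saddles follow from the definition of $\pi$. The pendant move is a birth followed by a face inclusion. The loop move is a face projection followed by a death. In our model these births and deaths are induced by adding an isolated vertex and collapsing a loop, so they send units to units. ∎

*Proof of Theorem 2.1(i).* Filter $CKh(\Gamma)$ by $|I|$, and identify the piece indexed by $I$ with $C(G_I)$ carrying the differential $(-1)^{|I|}d$. The first page is $\bigoplus N(G_I)$, with edge maps $\pm$restriction. All composites are nonzero, so we can change signs at the vertices to obtain $M(\Gamma)\otimes\mathbb Q$, uniquely up to an overall sign.

Counting circles shows that on $\Lambda^aB_S\otimes\Lambda^bZ_S$ we have, up to shifts,
$$i=|E\setminus S|+|I|,\qquad j/2=|E\setminus S|-a+b.$$
The homology of $C(G_I)$ has $a=b$ and $|E\setminus S|=d$. Thus $i-j/2=p$ on the first page, and the sequence collapses at the second. ∎

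## 5. Surgery cubes in monopole Floer homology

### 5.1. Cobordism maps

Choose a spin structure on each 3-manifold that occurs. A cobordism $W$ then has a relative class $w_2\in H^2(W,\partial W;\mathbb Z/2)$. Choose signs $\varepsilon(\mathfrak s)$ with
$$\varepsilon(\mathfrak s+x)=(-1)^{\langle x\smile w_2,[W]\rangle}\varepsilon(\mathfrak s).$$
For a formal variable $z\in H_2(W;\mathbb Q)$, put
$$Z(W;z)=\sum_{\mathfrak s}\varepsilon(\mathfrak s)\,e^{\langle c_1(\mathfrak s),z\rangle/2}\,\widehat{HM}(W,\mathfrak s),\qquad Z(W)=Z(W;0).$$
These maps are well defined and compatible with composition, up to sign. The signs play the same role as those of [LRS2, §4].

We need two facts from [KM1, §39]. First, the blow-up formula gives
$$Z(W\#\overline{\mathbb{CP}}{}^2;z+xE)=\pm\theta(x)Z(W;z),$$
where $E$ is the exceptional class. Second, let $W$ be a negative definite cobordism between rational homology spheres, with $b_1=0$. Then, modulo torsion,
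$$\widehat{HM}(W,\mathfrak t)\,e_{\mathfrak s}=U^{-(c_1(\mathfrak t)^2+b_2(W))/8}\,e_{\mathfrak s'},\tag{5}$$
where $\mathfrak s$ and $\mathfrak s'$ are the restrictions of $\mathfrak t$.

### 5.2. The cube

Let $J\subset Y$ be a framed link, so that each component determines a triad $(Y,Y_0,Y_1)$. For $I\subset J$, let $Y_I$ be obtained by 1-surgery on $I$ and 0-surgery on $J\setminus I$.

**Proposition 5.1.** *There is a complex $\mathcal C(Y,J)=\bigoplus_I\widehat C_\bullet(Y_I)$, filtered by $|I|$. Its spectral sequence consists of $R$-modules, and the first page is $\bigoplus Z(Y_I)$ with edge maps $\pm Z(Y_I\to Y_{I+j})$. It has the following properties.*

*(a) For $J'\subset J$ there is a quasi-isomorphism $\mathcal C(Y,J')\to\mathcal C(Y,J)$, filtered with respect to $J'$. On each graded piece it is the corresponding map for $J\setminus J'$. These maps compose up to sign on homology, and so identify $H(\mathcal C(Y,J))$ with $Z(Y)$.*

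*(b) A cobordism $W$ containing a framed product $[0,1]\times J$ induces a filtered chain map. It gives $\pm Z(W)$ on homology, and $\pm Z(W_I)$ on the first page, where $W_I$ is the surgered cobordism. The same holds with a weight $z$ supported away from $[0,1]\times J$.*

*(c) For $j\in J$, projection to the face $j\notin I$ induces $\pm Z(Y\to Y_0)$. Inclusion of the face $j\in I$ induces $\pm T^{-1}Z(Y_1\to Y)$ in each mod 2 grading, for a universal $T\in R^\times$.*

*Proof.* Modulo 2 this is the construction of [KMOS, §5] and [Bl], dualized from $\widecheck{HM}$ to $\widehat{HM}$. We explain how the signs enter; compare [LRS2, §4.2], [Sc] and [QY].

Consider the poset $\{\infty<0<1\}^J\times\{0<1\}$, whose last factor records $W$. For $x<x'$, the cobordism $W_{xx'}$ contains the hypersurfaces $Y_y$ with $x<y<x'$. For each coordinate that runs from $\infty$ to $1$, it also contains a 3-sphere surrounding a $(-1)$-sphere. Bloom's polytope of metrics $P_{xx'}$ has one facet for each of these hypersurfaces. The facet of $Y_y$ is $P_{xy}\times P_{yx'}$.

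Choose the signs $\varepsilon$, the homology orientations and the polytope orientations first for $x$ the least element of the poset. The composition rules then determine them for all $x$, consistently. Let $D_{xx'}$ count monopoles over $P_{xx'}$ with weights $\varepsilon$.

On a facet broken along a 3-sphere, solutions occur in pairs, related by conjugating the spin$^c$ structure on $\overline{\mathbb{CP}}{}^2$. The two have the same orientation [LRS2, §4.2]. They have opposite $\varepsilon$, since $w_2$ is nonzero on the $(-1)$-sphere. So these facets contribute nothing, and the others give $D^2=0$. The cubes and the maps in (a) and (b) are subquotients of this complex. Subquotients in two directions give their commutativity up to sign and homotopy. The filtered $U$-map is defined by inserting the point class, as in [Bl].

By filtering, it remains to treat a single component. Over $\mathbb Z/2$, [KMOS, Proposition 5.6] shows that the composite
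$$\widehat C(Y)\to\operatorname{Cone}\big(\widehat C(Y_0)\to\widehat C(Y_1)\big)\to\widehat C(Y)$$
induces multiplication by $\sum_{k\ge0}U^{k(k+1)/2}$. The proof cuts the cobordism along $S^1\times S^2$. One piece is the complement of a circle in $[0,1]\times Y$. The other is standard, and the coefficients of the series count reducible solutions on it.

The sign $\varepsilon$ is constant on the first piece. On the second it is determined, up to an overall sign, by the two $(-1)$-spheres. So the same argument gives $\pm T$ in each mod 2 grading, for a universal $T\in\mathbb Z[[U]]$ with odd constant term. This is a unit in $R$. The triangle detection lemma [LRS2, §4.2] now gives (a) and (c). ∎

### 5.3. Alternating links

Let $G$ be a connected positive plane graph. Push its white surface into the 4-ball and take the double branched cover. After removing a ball, we obtain a negative definite cobordism $P_G:\Sigma(L_G)\to S^3$, with $H_2(P_G)=\mathbb Z^V/\mathbb Z$ and form $-|z|^2$ [GL]. The chosen lift of $\infty$ fixes the sign of this identification. Define
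$$\Psi_G=e^{-E_2|z|^2/24}\,Z(P_G;z):Z(L_G)\to R[[z]].$$

**Proposition 5.2.** *The map $\Psi_G$ is an isomorphism onto $M(G)\otimes R$. Properties (a)–(c) of Proposition 4.2 hold for it up to factors in $\mathbb G$, with $\sigma(z_e)$ in place of $z_e$. In (b) the factor is $\pm1$.*

*Proof.* Contracting an edge or identifying two vertices cuts a band of the white surface. So $P_G$ is the composite of that cobordism with the new $P$, which gives (b). A loop changes the white surface by an isotopy, which gives (c).

A pendant edge adds an unknotted Möbius band to the surface, and so blows up $P_G$. For any other new edge $e$, the composite of $G\to G+e$ with $P_{G+e}$ is also $P_G\#\overline{\mathbb{CP}}{}^2$. Indeed, two consecutive cobordisms of a triad compose to the blow-up of the reversed third. In both cases, comparing intersection forms shows that $z$ has component $\pm z_e$ on the exceptional class. The blow-up formula and (4) give (a).

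Starting from a spanning tree and adding the other edges gives a cobordism $Q_G:S^3\to\Sigma(L_G)$. By the preceding paragraph, $Q_G\cup P_G$ has the diagonal lattice $\mathbb Z^E$, in which $z$ has coordinates $z_e$. The orthogonal complement $H_2(Q_G;\mathbb Q)$ is then $H_1(G;\mathbb Q)$. Hence
$$Z(P_G;z)\,Z(Q_G;u)(1)=\pm\prod_e\theta(z_e+u_e).$$
Since $\sum(z_e+u_e)^2=|z|^2+|u|^2$, identity (4) shows that the image of $\Psi_G$ contains $M(G)\otimes R$. By Lemma 3.1, this submodule is saturated and has rank $\det G$. Since $\Sigma(L_G)$ is an $L$-space [Bl], $Z(L_G)$ is free of the same rank. The first claim follows. ∎

*Proof of Theorem 2.1(ii) and (v).* Let $J$ consist of the lifts of the crossing arcs at the negative edges. The first page of $\mathcal C(\Sigma(L),J)$ is $M(\Gamma)\otimes R$, with signs fixed as in Section 4. This proves (ii).

The involution $\tau$ preserves $J$. It extends over each $P_{G_I}$, acting by $-1$ on $H_2$. So it acts on the first page by $f(z)\mapsto\pm f(-z)=\pm(-1)^df(z)$. The sign is independent of $I$, because the edge maps are nonzero. ∎

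## 6. Naturality

We prove Theorem 2.1(iv) for both theories at once. In the Khovanov theory, let $T$ denote the operator $(-1)^d$. Then Proposition 5.1(c) holds there too: on the face $j\in I$, our sign convention for the vertex differentials is reversed, and correcting it multiplies by $(-1)^d$. In both theories, $T$ commutes up to sign with homogeneous maps. Write $\doteq$ for equality up to $\mathbb G$ in the Floer theory and up to sign in the Khovanov theory.

Call a movie between ample diagrams *algebraic* if there is a homogeneous chain map $m$, of homological degree $q$, such that in both theories the movie's map is induced by a morphism of spectral sequences that is $\doteq T^qm$ on the second page.

Composites of algebraic movies are algebraic. So is the inverse of an algebraic isotopy. In that case $m\otimes\mathbb Q$ is a quasi-isomorphism, so $m$ is a homotopy equivalence by the graded Nakayama lemma.

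### 6.1. Elementary moves

Consider the following moves, each supported in a disk.

1. Add a positive pendant edge.
2. Add a positive edge whose ends are distinct and not joined by a negative path. This is move 1 followed by a saddle.
3. Add two parallel edges of opposite signs.
4. At a vertex $v$, attach a positive triangle $vxy$ and negative edges parallel to $xv$ and $xy$. This is the birth of $x$ together with Reidemeister moves.
5. Remove a positive loop.
6. Contract two edges of opposite signs in series.
7. Remove a block at $v$ with positive edges $vv',vw_1,vw_2$ and negative edges $w_1v',w_2v'$, in which the two paths of length two are adjacent. This is move 6 twice, a death, and move 5.
8. In the presence of a further positive edge $ab$, replace a star with negative edges $wa,wb$ and positive edge $wc$ by a triangle with negative edge $ab$ and positive edges $ac,bc$. This is a third Reidemeister move.

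We use three standard properties of the odd Khovanov maps [Pu, MW].

- They preserve the filtration by crossings outside the disk. On the graded pieces they are, up to sign, the maps of the resolved diagrams.
- The maps of the second move have component $\pm1$ on the resolution that is planar isotopic to the simpler diagram.
- The map of the third move is a map of cones at the central crossing. It is $\pm1$ on the resolution that the move leaves unchanged.

**Lemma 6.1.** *Between ample diagrams, moves 1–8 are algebraic.*

*Proof.* Call a negative edge *inner* or *outer* according to whether it lies in the disk. In both theories the move is induced by a chain map $f$ that preserves the outer filtration and induces the corresponding move on each outer resolution. In the Floer theory, one drops the inner components by Proposition 5.1(a), applies (b), and adds the new inner components.

*Moves 1–4.* The source has no inner edges, so $f$ preserves the total filtration. On the first page it is the move followed by projection to the face where the inner edges are deleted. This composite is the sequence of bands and pendant moves that adds the new positive edges. In the Floer theory this is an isotopy of surfaces, and in the Khovanov theory it follows from the description of the second move. By Propositions 4.2 and 5.2, at each outer resolution the map is $\doteq$ multiplication by $\prod\sigma(z_e)$, over the new positive edges. This map is injective.

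*Moves 5–7.* The target has no inner edges. If the source has $k$ of them, then $f$ lowers the total filtration by at most $k$. On the first page it is inclusion of the face where the inner edges are contracted, followed by the move. Apart from the factor $T^{-k}$, this contracts the positive edges involved and removes the resulting loops. So at each outer resolution the map is $\doteq T^{-k}$ times restriction. This map is surjective.

In both cases the maps commute with the outer edge maps, which are nonzero. So the undetermined factor is the same at every outer resolution, once the usual signs are inserted to make $m$ a chain map.

*Move 8.* Fix an outer resolution, and let $O$ be the positive graph outside the star, including the extra edge $ab$. Let $O^+$ be $O$ with one more positive edge $bc$, next to the star. The graphs $O\cup\text{star}$ and $O\cup\text{triangle}$ represent a non-split alternating link, because the two edges $ab$ cancel. Its Khovanov homology is thin. By Theorem 2.1(i) and Nakayama's lemma, each of the two complexes $M$ is homotopy equivalent to a free module in one degree. Call these modules $H_*(O)$ and $H_\triangle(O)$. The same applies to $O^+$.

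Contracting $wa$ in $O^+\cup\text{star}$ gives $O\cup\text{triangle}$. We thus have two $A$-linear maps
$$\mu:H_*(O)\to H_*(O^+),\qquad \beta:H_\triangle(O)\to H_*(O^+).$$
The first is multiplication by $\sigma(z_b-z_c)$. The second is the face inclusion, of degree one.

Let $\phi$ and $\phi^+$ be the maps of the move for $O$ and $O^+$, in either theory. Let $\mu':H_\triangle(O)\to H_\triangle(O^+)$ be multiplication by $\sigma(z_b-z_c)$. The move commutes with the band that adds the edge $bc$ of $O^+$. It also carries the band at the central crossing $wa$ to the band that adds the triangle's edge $bc$. Therefore
$$\phi^+\mu\doteq\mu'\phi,\qquad \phi^+T\beta\doteq\mu'.$$
It follows that $T\beta\phi\doteq\mu$.

The map $\mu'$ is injective at the origin, because $H_\triangle$ lies in degree zero. So $\beta$ is injective at the origin, and hence split injective over $A$. The last identity over $R$ shows that $\operatorname{im}\mu\subset\operatorname{im}\beta$ over $A$. Thus $m_O=\beta^{-1}\mu$ is $A$-linear, and $\phi\doteq T^{-1}m_O$ in both theories. The maps $m_O$ commute with the outer restrictions, and as before the undetermined factor does not depend on $O$.

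It remains to pass from the outer filtration to the total one. In the total complex, cancel first the differential at each vertex and then the acyclic summands of the inner complexes. The homological perturbation lemma applies, since the filtrations are finite, and the resulting equivalences preserve both filtrations. On the reduced complex the two filtrations differ by a constant, so $f$ becomes filtered, with first page $\bigoplus\phi$. The same cancellation in $M(\Gamma)$ is $A$-linear and induces the same maps on first pages. It transports $\bigoplus m_O$ to the required $m$. ∎

### 6.2. Movies of ample diagrams

**Lemma 6.2.** *Every link has an ample diagram. Every cobordism between ample diagrams with no empty level is isotopic to a composite of moves 1–8, and inverses of the isotopies among them, through ample diagrams.*

*Proof.* First ignore ampleness and connectedness. A negative kink is made by a second move followed by removal of a positive kink. The mirror form of the third move is obtained from the given form by second moves, and a second move supplies the extra edge in move 8. Births and deaths take the forms 4 and 7 after Reidemeister moves and their inverses are inserted. A saddle can be put in a white region by passing a strand over it, and it becomes move 2 after a negative kink is added. So we may assume that the movie consists of the listed local moves.

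*Padding.* We define an isotopy supported near an arc in a region of the diagram.

- Along a white arc from $v$ to $v'$, add a positive pendant edge $vx$, and then two edges $xv'$ of opposite signs. Do this twice, in parallel.
- Along a black arc in $v$, add a positive loop at one end of the arc. Then split $v$ along the arc by the inverse of move 6. The two halves are now joined by a positive edge and by a path of two edges of opposite signs. Do this twice, in series.

Each of these steps takes an ample diagram to an ample diagram. For a white arc, the new negative edge has a new endpoint, and once it is present the new positive edges lie on a positive cycle. For a black arc, the two halves remain positively connected. They are not negatively connected, since the original negative edges form a forest.

A completed padding connects its two ends by positive edges and not by negative ones. Its own positive edges satisfy condition 3 in any surrounding diagram. In the white case they are not bridges. In the black case each has exactly one end in the negative component of the middle vertex, which lies inside the padding.

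*Rings.* A *ring* around a disk consists of white arcs joining consecutive black regions along its boundary, and black arcs just outside these which cut those regions off. Suppose that:

- all negative crossings lie in disjoint ringed disks;
- each disk contains a single crossing or one side of a move 1–8;
- further arcs cut all regions into disks.

Then the padded diagram is ample. Indeed, the white arcs put the boundary vertices of each disk on a positive cycle, and the black arcs stop negative paths from leaving it. The three conditions thus reduce to the listed tangles, where they hold by inspection. This proves the first claim.

Call a system of disjoint arcs *full* if it has a small ring around each negative crossing and cuts all regions into disks. Any two full systems are related by arc slides, and hence by adding and deleting arcs through full systems.

For a step of the movie, choose a system as above with a ring around the disk of the move. Perform the move on the padded diagram. Before and after the move, this system can be enlarged to a full one, through ample diagrams. Paddings along disjoint arcs commute with each other and with the move. So the resulting movie is isotopic to the original one, preceded by an unpadding and followed by a padding. Since the two end diagrams are ample, these paddings can also be undone through ample diagrams. ∎

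Lemmas 6.1 and 6.2 prove Theorem 2.1(iv). For oriented $S$, the new movie induces the same Khovanov map up to sign [MW, Corollary 1]. Each elementary $m$ has the bidegree of the corresponding Khovanov chain map.

## 7. Modularity of the towers

We prove Proposition 2.2 by embedding $\mathcal V$ in the module of an alternating link. Call a band move $L\to L'$ *increasing* if its skein triangle $(L,L',L'')$ has nonzero determinants and $\det L'=\det L+\det L''$. The cobordisms covering $L\to L'$ and $L'\to L''$ are then negative definite.

**Lemma 7.1.** *There is a sequence of increasing bands from $K$ to $K_1\#L_G$, where $\det K_1=1$ and $G$ is a connected positive graph.*

*Proof.* Suppose $H_1(Y)\ne0$. Its order is odd, so the linking form has a cyclic orthogonal summand $\langle x\rangle$, of some order $n>1$.

The class $x$ is represented by the preimage of an arc with ends on $K$. Indeed, changing the homotopy class of the arc changes the class of its preimage by an arbitrary element of $(1-\tau_*)H_1(Y)=2H_1(Y)=H_1(Y)$.

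Replacing the trivial tangle around this arc by the rational tangle of slope $s$ gives a link $K(s)$. Let $\mu$ be the original slope and $\lambda$ the rational longitude. Then $|\mu\cdot\lambda|=n$ and $\det K(s)=|s\cdot\lambda|\det K/n$.

Choose $s$ with $s\cdot\lambda=1$, and put $K'=K(s)$. Adding a multiple of $\lambda$ to $s$, we can arrange that $Y$ is $\pm n/q$ surgery on the core in $\Sigma(K')$, with $q>n$ and with either sign. A band across the rational tangle takes $K$ to $K'\#B$, where $B$ is a two-bridge link of determinant $q$. The determinants in its skein triangle are $n$, $q$ and $q\mp n$, each multiplied by $\det K'$. For one of the two signs the band is increasing.

Since $\det K'$ is odd and smaller than $\det K$, we finish by induction. ∎

**Lemma 7.2.** *Let $L\to L'$ be increasing, and fix $\omega$.*

*(a) The map $m$ is injective on $H(M\otimes\mathbb C_\omega)$.*

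*(b) The matrix of $Z(L\to L')$ in the bases $e_{\mathfrak s}$ converges at $U=e^{2\pi i\omega}$ and is injective there.*

*Proof.* (a) Realize the band by move 2, as in Lemma 6.2. The map is induced by the first arrow of
$$0\to\mathcal L_\Gamma\to\mathcal L_{\Gamma+e}\to\mathcal L_{\Gamma/e}\to0.$$
The dimensions of the cohomology groups add up, so the long exact sequence is short exact.

(b) By (5), the entries are theta series, so they converge. Let $W'$ and $W''$ cover the bands $L\to L'$ and $L'\to L''$. Then $W'\cup W''=W\#\overline{\mathbb{CP}}{}^2$ for a 2-handle cobordism $W$. The exceptional sphere is the union of a cocore in $W'$ and a core in $W''$, so it has nonzero rational components in both. A generator of $H_2(W'';\mathbb Q)$ is therefore $y+cE$, with $y\ne0$ and $c\ne0$. This gives
$$Z\big(W'';x(y+cE)\big)\,Z(W')=\pm\theta(cx)\,Z(W;xy).$$
A spin$^c$ structure on $W$ is determined by its outgoing restriction and the value of $c_1$ on $y$. So the entries in each row of $Z(W;xy)$ have disjoint Fourier supports in $x$, and every column is nonzero. Thus the right side kills no nonzero constant vector, and neither does $Z(W')$. ∎

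*Proof of Proposition 2.2.* Let $N:Y\to Y_1=\Sigma(K_1)$ be the cover of the bands of Lemma 7.1, followed by $P_G$ on the summand $\Sigma(L_G)$. It is negative definite and is obtained from the homology sphere $Y_1$ by attaching 2-handles. So spin$^c$ structures on $N$ are the characteristic covectors $k$ of $\Lambda=H_2(N)$, and those on $Y$ are their classes modulo $2\Lambda$.

For $z\in H_2(P_G)$, formula (5) gives $Z(N;z)e_{\mathfrak s}=U^{-b/8}\Theta_{\mathfrak s}(z)\,e$, where $b=\operatorname{rank}\Lambda$, $e$ is the generator for $Y_1$, and
$$\Theta_{\mathfrak s}(z)=\sum_{k\in\mathfrak s}\varepsilon(k)\,U^{-k^2/8}e^{\langle k,z\rangle/2}.$$
Here $\varepsilon(k+2x)=(-1)^{\langle x,w\rangle}\varepsilon(k)$ for a characteristic vector $w\in\Lambda$. These are the theta functions of $\Lambda$ with characteristic $(w/2,w/2)$. Put $\widetilde\Theta_{\mathfrak s}=e^{-E_2|z|^2/24}\Theta_{\mathfrak s}$. Poisson summation and the transformation law of $E_2$ give
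$$\widetilde\Theta\Big(\frac z{\gamma_{21}\omega+\gamma_{22}},\gamma\omega\Big)=(\gamma_{21}\omega+\gamma_{22})^{b/2}\rho'(\gamma)\,\widetilde\Theta(z,\omega)\tag{6}$$
with constant invertible matrices $\rho'(\gamma)$.

For each $\omega$, the functions $\Theta_{\mathfrak s}$ are linearly independent. Indeed, $Z(N;z)$ is a product of the matrices in Lemma 7.2(b) with $Z(P_G;z)$, whose entries have disjoint Fourier supports.

Let $\Gamma_1$ be an ample diagram of $K_1$. The one-point union $\Gamma_1\vee G$ is ample, and its complex is $M(\Gamma_1)\otimes M(G)$. By Propositions 5.1(b) and 5.2, the last part of $N$, multiplied by $e^{-E_2|z|^2/24}$, induces the inclusion of this complex into $M(\Gamma_1)[[z]]$, up to sign. The module $\mathcal V$ of $\Gamma_1$ has rank one, so it is free on a homogeneous generator.

Together with Theorem 2.1(iv), this gives a homogeneous $A[\Delta^{-1}]$-linear map
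$$\varphi:\mathcal V\to M(G)[\Delta^{-1}]$$
and a scalar $\nu\in\mathbb K^\times$ with $\varphi(\nu e_{\mathfrak s})=\widetilde\Theta_{\mathfrak s}$. By Lemma 7.2(a), $\varphi$ is injective at every $\omega$. The $\widetilde\Theta_{\mathfrak s}$ are holomorphic, lie in the image subbundle, and are independent at every $\omega$. They therefore form a holomorphic frame for it.

Finally, an element of $M(G)[\Delta^{-1}]$ of degree $d$ satisfies (6) with weight $-d$ and no matrix. Expanding $\varphi(v)$ in the frame $\widetilde\Theta_{\mathfrak s}$ gives the transformation law of Proposition 2.2. ∎

## References

[BHL] J. Baldwin, M. Hedden, A. Lobb, *On the functoriality of Khovanov–Floer theories*, Adv. Math. 345 (2019).

[Bl] J. Bloom, *A link surgery spectral sequence in monopole Floer homology*, Adv. Math. 226 (2011).

[Da] A. Daemi, *Abelian gauge theory, knots and odd Khovanov homology*, arXiv:1508.07650.

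[GKMP] S. Gukov, V. Krushkal, L. Meier, D. Pei, *A new approach to (3+1)-dimensional TQFTs via topological modular forms*, preprint (2025).

[GL] C. Gordon, R. Litherland, *On the signature of a link*, Invent. Math. 47 (1978).

[Gr] J. Greene, *Lattices, graphs, and Conway mutation*, Invent. Math. 192 (2013).

[KM1] P. Kronheimer, T. Mrowka, *Monopoles and three-manifolds*, Cambridge University Press, 2007.

[KM2] P. Kronheimer, T. Mrowka, *Filtrations on instanton homology*, Quantum Topol. 5 (2014).

[KMOS] P. Kronheimer, T. Mrowka, P. Ozsváth, Z. Szabó, *Monopoles and lens space surgeries*, Ann. of Math. 165 (2007).

[LRS1] J. Lin, D. Ruberman, N. Saveliev, *A splitting theorem for the Seiberg–Witten invariant of a homology $S^1\times S^3$*, Geom. Topol. 22 (2018).

[LRS2] J. Lin, D. Ruberman, N. Saveliev, *On the Frøyshov invariant and monopole Lefschetz number*, arXiv:1802.07704.

[LRS3] J. Lin, D. Ruberman, N. Saveliev, *On the monopole Lefschetz number of finite order diffeomorphisms*, Geom. Topol. 25 (2021).

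[Ma] L. Ma, *A surgery formula for the Casson–Seiberg–Witten invariant of integral homology $S^1\times S^3$*, J. Topol. 14 (2021).

[MRS] T. Mrowka, D. Ruberman, N. Saveliev, *Seiberg–Witten equations, end-periodic Dirac operators, and a lift of Rohlin's invariant*, J. Differential Geom. 88 (2011).

[Mul] D. Mullins, *The generalized Casson invariant for 2-fold branched covers of $S^3$ and the Jones polynomial*, Topology 32 (1993).

[Mum] D. Mumford, *Abelian varieties*, Oxford University Press, 1970.

[MW] J. Migdail, S. Wehrli, *Functoriality of odd and generalized Khovanov homology in $\mathbb R^3\times I$*, arXiv:2410.23455.

[ORS] P. Ozsváth, J. Rasmussen, Z. Szabó, *Odd Khovanov homology*, Algebr. Geom. Topol. 13 (2013).

[OS] P. Ozsváth, Z. Szabó, *On the Heegaard Floer homology of branched double-covers*, Adv. Math. 194 (2005).

[Pu] K. Putyra, *A 2-category of chronological cobordisms and odd Khovanov homology*, Banach Center Publ. 103 (2014).

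[QY] H. Qiu, F. Ye, *Monopole triangle over integers*, arXiv:2606.29882.

[RS] D. Ruberman, N. Saveliev, *Monopole Lefschetz numbers and the triangulation conjecture*, arXiv:2612.44232.

[Sc] C. Scaduto, *Instantons and odd Khovanov homology*, J. Topol. 8 (2015).

[SVZ] D. Spyropoulos, R. S. Vidyarthi, C. Zhang, *Plane Floer homology and the odd Khovanov homology of 2-knots*, arXiv:2603.22033.
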